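\documentclass[12pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage[margin=2cm]{geometry}
\setlist{topsep=3pt,itemsep=1pt,parsep=0pt}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\B{\mathcal{B}}

\title{\bf Orders for which every Steiner triple system\\ has a parallel class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A conjecture from the 1980s asserts that, for each $v\equiv3\pmod 6$ with $v\ge15$, some Steiner triple system of order $v$ has no parallel class. We disprove this conjecture. We show that there are infinitely many orders for which every Steiner triple system has a parallel class, and in fact at least $x/(\log x)^{O(1)}$ such orders up to $x$. These orders $v$ are specified by arithmetic conditions, one of which is that $v-2$ is prime. We also prove an absorption theorem, valid in every large Steiner triple system, that reduces the search for a parallel class to a problem about sums in a finite abelian group.
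\end{abstract}

\section{Introduction}

A \emph{Steiner triple system} $(V,\B)$ of order $v$ consists of a set $V$ of $v$ \emph{points} and a set $\B$ of $3$-subsets of $V$, its \emph{triples}, that cover each pair of points exactly once. The possible orders are the integers congruent to $1$ or $3$ modulo $6$ (see \cite{ColRos}). We call a set of pairwise disjoint triples a \emph{matching}. A \emph{parallel class} is a matching that covers $V$, so it can exist only when $v\equiv3\pmod6$.

Brouwer \cite{Bro} conjectured that every Steiner triple system has a matching that misses at most four points. Following progress in \cite{AKS,KPSY}, Montgomery \cite{MonRBS} proved this for large $v$. When $v\equiv3\pmod 6$, this leaves the question of whether the last three points can be covered. Kwan \cite{Kwa} showed that they can in almost all systems. However, it has been conjectured since at least 1984 (see \cite{BryHor,ColRos}) that a system with no parallel class exists for every $v\equiv3\pmod6$ with $v\ge15$. Examples are known for $v\in\{15,21\}$, and Bryant and Horsley \cite{BryHor} found examples for a sparse infinite set of orders. Bryant, Colbourn, Horsley and Wanless \cite{BCHW} came close for all orders. They constructed systems with only $o(v)$ disjoint parallel classes, and used them to obtain systems with high chromatic index.

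As far as we know, $3$ and $9$ were the only orders at which a parallel class was known to be forced. Our main result is that the conjecture fails for infinitely many orders.

\begin{theorem}\label{t:main}
There are infinitely many $v\equiv3\pmod6$ such that every Steiner triple system of order $v$ has a parallel class. For large $x$, at least $x/(\log x)^{O(1)}$ of the integers up to $x$ have this property.
\end{theorem}

The orders that we use can be described arithmetically.

\begin{theorem}\label{t:orders}
There is an integer $C_0\ge3$ such that every Steiner triple system of order $v$ has a parallel class whenever
\begin{enumerate}[label={\rm(\roman*)}]
\item $v-2$ is prime;
\item $v-3$ is divisible by $C_0!$ and by a power of $3$ that exceeds $(\log v)^{C_0}$; and
\item no integer within $(\log v)^{C_0}$ of $v$ is divisible by a square that exceeds $\exp((\log\log v)^2)$.
\end{enumerate}
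\end{theorem}

In particular, the bound $o(v)$ in \cite{BCHW} cannot be replaced by $0$. If $v$ is as in Theorem~\ref{t:orders} and $4$ divides the order of the group generated by $-1$ and $-2$ modulo $v-2$, then the system of order $v$ constructed in \cite{BCHW} has no two disjoint parallel classes. For any such order, both results are best possible.

The obstructions in \cite{BCHW,BryHor} come from labelling the points with elements of an abelian group so that most triples have the same sum. Our third result attaches a group to an arbitrary system. A set of points is \emph{matchable} if it is the union of a matching. A \emph{character} is a homomorphism to $\R/\Z$, and $\|\theta\|$ is the distance from $\theta$ to the nearest integer. Throughout, $K=\lceil(\log v)^{13}\rceil$.

\begin{theorem}\label{t:absorb}
Let $(V,\B)$ be a Steiner triple system of order $v\to\infty$. There are a set $V^*$ of $(1-o(1))v$ points, an abelian group $A$ of order at most $2^K$, a map $g:V^*\to A$, an element $c\in A$ and a set $E\subseteq A$ of size at most $K$ with the following properties. When $3$ divides $|Y|$, write $d(Y)=\sum_{x\in Y}g(x)-(|Y|/3)c$.
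\begin{enumerate}[label={\rm(\alph*)}]
\item Let $Z\subseteq V^*$ and $S\subseteq V$ have size at most $v^{0.99}$. There is a set $R\subseteq V\setminus(S\cup Z)$ with $|R|\le K|Z|$ such that $R\cup(Z\setminus Y)$ is matchable whenever $Y\subseteq Z$, $3$ divides $|Y|$, and $d(Y)$ is an integer combination of the elements of $E$ with coefficients of absolute value at most $|Z|$.
\item If $\chi$ is a nonzero character of $A$ with $\|\chi(a)\|\le v^{-0.1}$ for all $a\in E$, then no arc of length $v^{-0.1}$ contains $\chi(g(x))$ for $0.9v$ points $x\in V^*$.
\end{enumerate}
\end{theorem}

Theorem~\ref{t:absorb} draws on earlier ideas. Finding switchers through an expander decomposition is due to Montgomery \cite{MonRBS}, as is the template with which we combine absorbers \cite{MonTrees}. Absorption of zero-sum sets in a given group was developed by M\"uyesser and Pokrovskiy \cite{MuyPok}.

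We call $d(Y)$ the \emph{defect} of $Y$, and the defect of a matching is that of its union. The route to Theorem~\ref{t:orders} is as follows. In a system with no parallel class we find a few exceptional points such that the sets of defects available at them have a sumset that misses a certain element. Pairs labelled $a$ and $c-2a$, familiar from the Wilson--Schreiber construction (see \cite{BCHW}), force the densities of these sets to total at least $1-o(1)$. So Kneser's inequality is almost tight for them. This means that either the sets are intervals, which we rule out with a second moment inequality, or two of them have density about $1/2$. In the latter case the system turns out to be the Wilson--Schreiber system over $\Z_{v-2}$, which has a parallel class.

Section~\ref{s:absorb} contains the proof of Theorem~\ref{t:absorb}. Section~\ref{s:reduce} sets up the sumset problem, and Section~\ref{s:main} solves it. We end this section with some notation. Let $x\circ y$ be the third point of the triple through $x$ and $y$, and let $x\circ x=x$. We put $e(\theta)=e^{2\pi i\theta}$, and $f\gg f'$ means $f'=O(f)$. A \emph{signed sum} has coefficients in $\{0,\pm1\}$. A list of group elements is \emph{dissociated} if its subset sums are distinct. Each member of a set is a signed sum of any maximal dissociated subset (see \cite{TaoVu}). We write $\mu$ for the uniform probability measure on a finite group. Kneser's theorem (see \cite{TaoVu}) states that if $Y_1,\dots,Y_n$ are nonempty subsets of a finite abelian group and $H$ is the stabiliser of their sum, then
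\[
\mu(Y_1+\dots+Y_n)\ge\mu(H)+\sum_{i}\big(\mu(Y_i+H)-\mu(H)\big).
\]

\section{Proof of Theorem \ref{t:absorb}}\label{s:absorb}

An \emph{absorber} for a set $Q$ of points is a set $R$, disjoint from $Q$, such that $R$ and $R\cup Q$ are both matchable. We call $Q$ \emph{absorbable} if, for every set $S$ of at most $v^{0.999}$ points, it has an absorber of size at most $\log^7v$ that avoids $S$.

\begin{lemma}\label{l:six}
Choose $x,y,q_1,q_3,q_5\in V$ independently and uniformly. Let $z=x\circ y$, $q_2=q_1\circ x$, $q_4=q_3\circ y$ and $q_6=q_5\circ z$. With probability $1-o(1)$, the set $Q=\{q_1,\dots,q_6\}$ has six points and is absorbable.
\end{lemma}

\begin{proof}
Choose $r_1,\dots,r_4,u_0$ independently and uniformly, and let $r_5=r_1\circ r_3$ and $r_6=r_2\circ r_4$. For $1\le i\le 6$, let $u_{2i-1}=u_{2i-2}\circ q_i$ and $u_{2i}=u_{2i-1}\circ r_i$. Call the resulting list of $28$ points a \emph{configuration}. Its \emph{ends} are $u_0$ and $u_{12}$, and its other entries are \emph{interior}.

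Each $u_i$ is uniform and independent of the list of points $x,y,z,q_j,r_j$. Also, every proper interval of the sequence $q_1,r_1,\dots,q_6,r_6$ has a term that is uniform and independent of its other terms. Indeed, if the interval has between one and five of the $r_j$, then it has one or two terms from $r_1,r_3,r_5$ or from $r_2,r_4,r_6$. Otherwise it is a single $q_j$, or it omits only $q_1$ and we can take $q_2$. It follows that any two entries of a configuration, other than the two ends, are independent and uniform.

Suppose that the entries are distinct. Then the interior together with $u_0$ is matchable, using the triples $\{u_{2i-2},q_i,u_{2i-1}\}$, $\{r_1,r_3,r_5\}$, $\{r_2,r_4,r_6\}$ and $\{x,y,z\}$. The interior together with $u_{12}$ is also matchable, using $\{u_{2i-1},r_i,u_{2i}\}$, $\{x,q_1,q_2\}$, $\{y,q_3,q_4\}$ and $\{z,q_5,q_6\}$.

From a point $a$, \emph{propose} a move by choosing one of the two ends at random, and then a uniform configuration with that end equal to $a$. Let $P(a,b)$ be the probability that the other end is $b$. This is symmetric in $a$ and $b$. Starting with the partition $\{V\}$, repeatedly split a part $C$ into $C'$ and $C\setminus C'$ whenever $|C'|\le|C|/2$ and $\sum_{a\in C',\,b\in C\setminus C'}P(a,b)<|C'|/\log^2v$. A point is on the smaller side at most $\log_2v$ times. So the ends of a random configuration lie in the same final part with probability $1-o(1)$.

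Consider the walk that accepts a proposal with probability $1/2$ if it stays within a part, rejects it otherwise, and records the configurations it accepts. This walk is reversible with respect to the uniform distribution. By Cheeger's inequality (see \cite{LevPer}), its spectral gap on each part $C$ is at least $1/(8\log^4v)$. Hence, for any number of steps that is at least $n=\lceil\log^6v\rceil$, all transition probabilities within $C$ lie between $1/(2|C|)$ and $3/(2|C|)$.

Now take a random configuration. If its ends lie in the same part, join them by a walk of $3n$ steps conditioned on its endpoints. If we ignore one of the three blocks of $n$ steps, then the law of the other steps is at most $3$ times their law under two independent unconditioned walks from $u_0$ and $u_{12}$. Any two steps avoid one block.

For the unconditioned walks, a given interior entry of the initial or a recorded configuration equals another given interior entry, or a given position of a walk, with probability $O(1/v)$. To see this, note that both walks are stationary, and that each interior entry of a proposal is uniform given everything chosen earlier. For a later position on the same walk, reverse time. For an entry of the initial configuration, use its independence from the start of the walk concerned. Thus, with probability $1-o(1)$, the conditioned walk exists and has none of these coincidences.

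In that event, if $u_0\ne u_{12}$, erase loops to obtain a path from $u_0$ to $u_{12}$. Let $J$ consist of its inner vertices and the interiors of its configurations. Both $J\cup\{u_0\}$ and $J\cup\{u_{12}\}$ are matchable, so $J\cup\{r_1,\dots,r_6,u_0,\dots,u_{12}\}$ is an absorber for $Q$. If $u_0=u_{12}$, the same set with $J=\emptyset$ is an absorber.

For almost all choices of $(x,y,q_1,q_3,q_5)$, this construction succeeds with conditional probability at least $1/2$. Given that choice, each $r_i$ and $u_i$ is still uniform. So the comparison above shows that each of the $O(n)$ points used lies in $S$ with probability $O(|S|/v)$. Hence some successful outcome avoids $S$.
\end{proof}

An \emph{$x$-pair} is a pair of points that forms a triple with $x$. We next replace ``almost all'' in Lemma~\ref{l:six} by ``all'' on a suitable family.

\begin{lemma}\label{l:good}
There are a set $V^*$ of points and families of \emph{good} triples and \emph{good} pairs as follows. Good triples lie in $V^*$. Each $x\in V^*$ is in $(1/2-o(1))v$ good triples and has at least $v/5$ good $x$-pairs. If $\{x,y,z\}$ is good, then any disjoint union of a good $x$-pair, a good $y$-pair and a good $z$-pair has an absorber of size at most $\log^8v$ that avoids any given $v^{0.998}$ points.
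\end{lemma}

\begin{proof}
In the notation of Lemma~\ref{l:six}, call $\{q_1,q_2\}$ good if $Q$ is an absorbable $6$-set for at least $2/3$ of the choices of $(y,q_3,q_5)$. Call $\{x,y,z\}$ good if, for at least half of the choices of $(q_1,q_3,q_5)$, the set $Q$ is an absorbable $6$-set whose three pairs are good. Almost all triples are good. Delete the $o(v)$ points that are in more than $\varepsilon v$ other triples, where $\varepsilon\to0$ slowly, and delete the triples through them. This gives $V^*$ and the stated counts.

Let $P$ and $P'$ be disjoint good $x$-pairs. At least a third of the choices of $(y,q_3,q_5)$ give a $4$-set $L$ such that both $P\cup L$ and $P'\cup L$ are absorbable. If $J$ is the disjoint union of $L$ and absorbers for these two sets, then $J\cup P$ and $J\cup P'$ are matchable. Now, given good pairs $P_x,P_y,P_z$, choose new good pairs $P'_x,P'_y,P'_z$ whose union has an absorber $R'$. Choose sets $J_x,J_y,J_z$ as above. All of these can be taken disjoint and outside the given set. Their union is the required absorber.
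\end{proof}

The next lemma uses the theorem of Molloy and Reed \cite{MolRee} that a linear $3$-uniform hypergraph of maximum degree $\Delta$ has chromatic index at most $\Delta+O(\Delta^{2/3}\log^4\Delta)$.

\begin{lemma}\label{l:gram}
Let $\mathcal H\subseteq\B$ be a set of triples within $U\subseteq V$ such that each point of $U$ is in $(1/2-o(1))v$ of them. Each unit vector of $\R^U$ can be written as $\sum_{T\in\mathcal H}\alpha_T1_T$ with $\sum|\alpha_T|=O(1)$. Also, some matching in $\mathcal H$ misses only $O(v^{0.7})$ points of $U$.
\end{lemma}

\begin{proof}
Let $\Psi$ be the point-triple incidence matrix. Then $\Psi\Psi^{\mathsf T}$ is the sum of $v/2$ times the identity, the all-ones matrix, and a symmetric matrix with absolute row sums $o(v)$. So its inverse has absolute row and column sums $O(1/v)$, and has row sums $(2/3+o(1))/v$. Applying $\Psi^{\mathsf T}(\Psi\Psi^{\mathsf T})^{-1}$ to a unit vector proves the first claim. Applying it to the all-ones vector gives weights $p_T=(2+o(1))/v$ that sum to $1$ at each point. Keep each $T$ independently with probability $vp_T/3$. By Chernoff's bound we can make all degrees $v/3+O(v^{0.6})$. Now take a largest colour class in an optimal colouring.
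\end{proof}

Montgomery's template \cite[Lemma 10.7]{MonTrees} exists for every large $m$. It is a bipartite graph of maximum degree at most $100$, with $3m$ \emph{sinks} on one side, and $2m$ \emph{fixed} and $2m$ \emph{flexible} vertices on the other. The sinks can be matched onto the fixed vertices together with any $m$ flexible vertices.

\begin{proof}[\textbf{\textup{Proof of Theorem \ref{t:absorb}}}]
Take $V^*$ from Lemma~\ref{l:good}, fix $b_0\in V^*$, and start with $U=I=\{b_0\}$. While $|U|\le2v/3$, averaging gives a point $b$ that lies in at least $|U|/4$ good triples joining a point of $U$ to a point outside $U$. Add $b$ to $I$, and add these new points to $U$. After $O(\log v)$ rounds $|U|>2v/3$, and then each point of $V^*$ is in a good triple with two points of $U$. Hence $|I|=O(\log v)$, and each $x\in V^*$ has a vector $f(x)\in\Z^I$ for which $1_x-f(x)$ is a sum of $O(\log v)$ terms $\pm1_T$ with $T$ good. We take $f(b)=1_b$ for $b\in I$, extend $f$ linearly, and write $f(Y)$ for $f(1_Y)$. The coordinate sum of each $f(x)$ is $1$ modulo $3$.

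Let $f(T_1),\dots,f(T_n)$ be a maximal dissociated list of images of good triples, and let $\Phi$ be the matrix with these columns. Counting subset sums gives $n=O(\log^2v)$. By Lemma~\ref{l:gram}, each $f(x)$ equals $\Phi\alpha$ for a real vector $\alpha$ with entries $O(1)$. In particular, $\Phi$ has rank $|I|$. Let $A$ be the subgroup of $\Z^I/\Phi\Phi^{\mathsf T}\Z^I$ in which the coordinate sum is divisible by $3$, so that $|A|\le\det\Phi\Phi^{\mathsf T}\le2^K$. Let $E$ consist of the columns of $\Phi$, and put $g(x)=f(x)-f(b_0)$ and $c=-3f(b_0)$. Then $d(Y)$ is the class of $f(Y)$.

For (a), we are given that $f(Y)=\Phi\alpha+\Phi\Phi^{\mathsf T}\beta$, where $\alpha,\beta$ are integral and $|\alpha_i|\le|Z|$. The vector $\Phi^{\mathsf T}\beta$ is the shortest real preimage of $f(Y)-\Phi\alpha$ under $\Phi$, so its length is $O(\sqrt n|Z|)$. Thus $f(Y)=\sum\alpha'_if(T_i)$ with integers $\alpha'_i=O(\sqrt n|Z|)$. Substituting the expressions for $1_x-f(x)$ gives
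\[
1_Y=\sum_{T\text{ good}}c_T1_T,\qquad c_T\in\Z,\quad|c_T|\le m_T,
\]
where the integers $m_T$ do not depend on $Y$ and have sum $O(|Z|\log^4v)$.

All sets chosen below are disjoint from each other and from $S\cup Z$. Choose a good $z$-pair for each $z\in Z$. For each $T$, choose $2m_T$ sextuples, each consisting of a good $x$-pair for every $x\in T$. Given $Y$, we will match each $z\in Z\setminus Y$ with its pair, and absorb $m_T+c_T$ of the sextuples for $T$. Put $n_x=\sum_{T\ni x}m_T$. Of the $2n_x+1_Z(x)$ chosen $x$-pairs, exactly $n_x$ are then left over, whatever $Y$ is.

For each $x$ with $n_x>0$, take a template with $n_x<m=O(n_x)$. Identify the chosen $x$-pairs with flexible vertices. Use new good $x$-pairs for $m-n_x$ further flexible vertices and for the fixed vertices, and delete the other flexible vertices. Fix a good triple $\{x,y,z\}$, and let each sink be the union of a new good $y$-pair and a new good $z$-pair. Each edge of the template is now a sextuple of the kind in Lemma~\ref{l:good}. Whichever $n_x$ pairs are left over, they and the new sets can be partitioned into such sextuples. Finally, give every sextuple its own absorber. The union $R$ of all the chosen sets has $O(|Z|\log^{12}v)$ points and satisfies (a).

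For (b), represent $\chi$ by $\theta\in(\R/\Z)^I$ with $\Phi\Phi^{\mathsf T}\theta=0$. Put $\varepsilon=Kv^{-0.1}$, so that $\|\theta\cdot f(T)\|\le\varepsilon$ for all good $T$. Suppose that $\theta\cdot f(x)$ is within $\varepsilon$ of some $\theta_0$ for $0.9v$ points. Each $x\in V^*$ is in a good triple with two such points. Hence $\|3\theta_0\|=O(\varepsilon)$, and every $\theta\cdot f(x)$ is within $O(\varepsilon)$ of $\theta_0$. Subtracting the same multiple of $1/3$ from all coordinates of $\theta$ does not change $\chi$. So we may lift $\theta$ to a real vector with entries $O(\varepsilon)$. The integer vector $\Phi\Phi^{\mathsf T}\theta$ then has entries $o(1)$. Thus $\theta=0$, a contradiction.
\end{proof}

\section{Reduction to a sumset problem}\label{s:reduce}

We first show that the absence of a parallel class is witnessed at a few points. A \emph{cover} of a set $X$ is a matching that covers $X$ and each of whose triples meets $X$.

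\begin{lemma}\label{l:reduce}
Suppose that $(V,\B)$ has large order $v\equiv3\pmod6$ and no parallel class. Then $g$ can be extended to $V$, and there is a set $S$ of at most $v^{0.81}$ points, so that the following holds. For each integer $w$ with $K^{10}\le w\le v^{0.01}$, there are a set $\Gamma_w$ of characters of $A$ and a set $X=X_w\subseteq S$ of size at most $k=K^3w$. Let $G=G_w$ be the quotient of $A$ by the common kernel of $\Gamma_w$, with the norm $\|a\|=\max_{\chi\in\Gamma_w}\|\chi(a)\|$. Put $B(s)=\{a\in G:\|a\|\le s\}$ and $r=K^9/w$.
\begin{enumerate}[label={\rm(\alph*)}]
\item If $w'\ge K^2w$, then $\Gamma_w\subseteq\Gamma_{w'}$ and $X_w\subseteq X_{w'}$.
\item The elements of $E$ have norm at most $v^{-0.8}$. The points $x\notin X$ have weights $0<\nu_x\le r$ such that $\|d(T)\|\le\max_{x\in T}\nu_x$ for each triple $T$ that avoids $X$. Moreover, $\sum_{x\in S\setminus X}\nu_x\le K^{11}$, and $\nu_x\le v^{-0.79}$ for $x\notin S$.
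\item The set $S\setminus X$ is partitioned into four \emph{classes}. Call $X'\supseteq X$ \emph{admissible} if it has at most $v^{0.1}$ points and avoids some class. For each admissible $X'$ there are a set $\Omega$ of at most $v^{0.99}$ points, with $S\setminus X'\subseteq\Omega\subseteq V\setminus X'$, and an element $\tau\in d(V)+\langle B(r)\rangle$, such that $\|d(M)-\tau\|>1/5$ for every cover $M$ of $X'$ that avoids $\Omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
A \emph{switch} is a pair $(M,M')$ of matchings, each with at most three triples, that cover the same points outside $V^*$. Its \emph{value} $d(M')-d(M)$ does not depend on how $g$ is extended. Let $m=\lceil v^{0.8}\rceil$ and $S_0=\emptyset$. For $1\le j\le m$, let \emph{batch} $j$ be a maximal family of point-disjoint switches that avoid $S_{j-1}$ and have dissociated values. Obtain $S_j$ by adding their points to $S_{j-1}$, and put $S=S_m$. A batch has at most $K$ switches, and so at most $18K$ points. The value of a switch that avoids $S_j$ is a signed sum of the values in batch $i$, for every $i\le j$. Let $a_j(\chi)$ be the maximum of $\|\chi(a)\|$ over the values $a$ of such switches.

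For each $x\notin V^*$, choose a triple through $x$ whose other points are in $V^*\setminus S$, and define $g(x)$ so that this triple has defect $0$. Any triple $T$ forms a switch with a matching of triples of this shape, one for each point of $T\setminus V^*$. Each of these forms a switch with a chosen triple. Hence $\|\chi(d(T))\|\le4a_j(\chi)$ if $T$ avoids $S_j$.

The sets $\Delta_i=\{\chi:a_{iw}(\chi)\le iK^6/w\}$ increase with $i$. So $|\Delta_i|<2|\Delta_{i-1}|$ for some $i$ with $2\le i\le K+2$. Put $J=iw$ and $X=S_{J-w}$. Let $\Gamma_w$ consist of the characters $\chi$ such that
\[
a_j(\chi)\le K^6/j\ \text{ for }J\le j\le m,\qquad \|\chi(a)\|\le1/m\ \text{ for }a\in E.
\]
Then (a) holds. For $\chi\in\Gamma_w$, the set $\chi+\Delta_{i-1}$ lies in $\Delta_i$ and therefore meets $\Delta_{i-1}$. Thus $a_{J-w}(\chi)\le3K^7/w$. So (b) holds with $\nu_x=K^9/j$, where $j\le m$ is greatest such that $x\notin S_j$.

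For (c), partition $S\setminus X$ by batch number modulo $4$, and let $\Sigma$ be a class that $X'$ avoids. A \emph{state} is a matching obtained by choosing one side of each switch in $\Sigma$. We claim that there is a state $M_1$ with the following property. Every $b\in A$ with $\|b\|\le1/4$ is the sum of $d(M_2)-d(M_1)$, for some state $M_2$, and a combination of $E$ with coefficients at most $2Km$ in absolute value.

Let $j\le m$ be one of $J,2J,4J,\dots$. Attach to $j$ the batches in $\Sigma$ whose numbers are in $(J-w,J)$ if $j=J$, and in $[j/2,j)$ otherwise. There are at least $j/(10K)$ of them. So we can give each value $a$ in batch $j$ its own $4K$ blocks of $n_j=\lceil j/K^4\rceil$ batches. Up to a constant, a block can be set to contribute any of $0,a,\dots,n_ja$ to the defect of a state. Choose these multiples independently and uniformly. For each $a\in E$, also choose $4K$ independent uniform multiples from $0,a,\dots,ma$. Add everything up, and subtract the sum obtained when, for each $a$, half of the choices are least and half are greatest. This last choice defines $M_1$.

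The resulting random element of $A$ has nonnegative Fourier coefficients. If $\chi\notin\Gamma_w$, then $\|\chi(a)\|>1/m$ for some $a\in E$, or $\|\chi(a)\|\ge1/n_j$ for some value $a$ in one of the batches $j$ above. In either case the coefficient at $\chi$ is at most $2^{-4K}$. If $\chi\in\Gamma_w$, then $\cos2\pi\chi(b)\ge0$. By Fourier inversion, $b$ has probability at least $(1-2^{-3K})/|A|$. This proves the claim.

By sampling at rate $v^{-0.02}$, find $Z_0\subseteq V^*\setminus(S\cup X')$ of size $(1+o(1))v^{0.98}$ such that every point is in at least $v^{0.95}$ triples with two other points in $Z_0$. Apply Theorem~\ref{t:absorb}(a) to $Z=Z_0\cup(\Sigma\cap V^*)$, with $R$ avoiding $S\cup X'$. Apply Lemma~\ref{l:gram} to $U=V\setminus(X'\cup\Sigma\cup Z\cup R)$, and cover the remaining points of $U$ greedily using $Z_0$. This gives a matching $M_0$ that covers just $U$ and $O(v^{0.7})$ points of $Z_0$. Let $\Omega$ consist of $S\setminus X'$, $Z$, $R$ and the triples of $M_0$ that meet $S$. Let
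\[
\tau=d(V)-d(Z\cup R)-d(M_0)-d(M_1).
\]
Since $Z\cup R$ is matchable and avoids $X$, we have $\tau\in d(V)+\langle B(r)\rangle$.

Suppose that $M$ is a cover of $X'$ that avoids $\Omega$, with $\|d(M)-\tau\|\le1/5$. Delete from $M_0$ the triples that meet $M$, and cover the exposed points of $U$ using $Z_0$. Only $O(v^{0.1})$ triples change, and they all avoid $S$. So $d(M_0)$ changes by an element of norm $o(1)$. The new matching, $M$ and a state $M_2$ together cover $V\setminus(Z\cup R)$ and a subset $Y$ of $Z$. By the claim, we can choose $M_2$ so that Theorem~\ref{t:absorb}(a) applies to $Y$. This produces a parallel class, a contradiction.
\end{proof}

From now on, suppose that Theorem~\ref{t:orders} is false. Then there is a sequence of systems with no parallel class whose orders satisfy (i)--(iii) with $C_0\to\infty$. All asymptotics refer to this sequence, and we pass to subsequences freely. Put $N=(v-3)/6$ and $\Lambda=\exp((\log\log v)^2)$. Let $w_i=K^{300\cdot10^i}$ for $0\le i\le\omega$. We use Lemma~\ref{l:reduce} only with $w_0\le w\le w_\omega^2$. We let $\omega\to\infty$ so slowly that $w^{20}\le\min(\Lambda,(\log v)^{C_0})$ for all these $w$.

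For a character $\chi$, let $F(\chi)=\sum_{x\in V}e(\chi(g(x)))$ and $\Delta(\chi)=1+v^{-1}\sum_{T\in\B}\|\chi(d(T))\|$.

\begin{lemma}\label{l:F}
If $\chi\ne0$, $\Delta(\chi)\le v^{0.3}$ and $\|\chi(a)\|\le v^{-0.1}$ for all $a\in E$, then $F(\chi)=O(\Delta(\chi))$.
\end{lemma}

\begin{proof}
Summing $e(\chi(g(x)+g(y)))$ over ordered pairs of distinct points gives
\[
F(\chi)^2-F(2\chi)=(v-1)e(\chi(c))\overline{F(\chi)}+O(v\Delta(\chi)).
\]
Hence $|F(\chi)|$ is within $O(\Delta(\chi))$ of $0$ or of $v$. In the second case, all but $O(v^{0.5})$ of the values $\chi(g(x))$ lie in an arc of length $v^{-0.1}$, contrary to Theorem~\ref{t:absorb}(b).
\end{proof}

The next lemma shows that small quotients of $G$ give no obstruction. Call a subset of $G$ \emph{popular} for a point $t$ if it contains the defects of more than $v^{0.995}$ triples through $t$. Let $H$ be a subgroup that contains $B(r)$. Call $x\notin X$ a \emph{guide} for $H$ if the cosets $d(\{t,x,t\circ x\})+H$, for $t\in X$, are popular for the respective points $t$ and have sum $d(V)+H$. Note that this sum equals $\tau+H$ for every $\tau$ in Lemma~\ref{l:reduce}(c).

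\begin{lemma}\label{l:guide}
Let $H$ be a subgroup of $G$ and let $\bar G=G/H$.
\begin{enumerate}[label={\rm(\alph*)}]
\item If $B(w^{-6})\subseteq H$, then $|\bar G|$ has no square divisor greater than $\Lambda$.
\item If $B(r)\subseteq H$ and $|12\bar G|\le w^2$, then $H$ has a guide. If, moreover, $|\bar G|$ is bounded, then all but $o(v)$ points are guides.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $n_a$ be the number of points with label $a\in\bar G$. All but $w^7v$ triples have defect in $H$. So Lemma~\ref{l:F} and Parseval's identity give $\sum_a(n_a-v/|\bar G|)^2=O(w^{14})$. If $n$ is a nearest integer to $v/|\bar G|$, then $|n_a-n|\le4(n_a-v/|\bar G|)^2$. Hence $v=n|\bar G|+O(w^{14})$, and (a) follows from condition (iii).

In (b) we therefore have $|\bar G|\le6\Lambda w^2=v^{o(1)}$, and each $n_a$ is $v^{1-o(1)}$. For every point $x$,
\[
\sum_{T\ni x}d(T)=d(V)+3Ng(x)-Nc.
\]
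The exponent of the Sylow $3$-subgroup of $\bar G$ is at most $3w^2$, so it divides $N$. Thus $3Na=Nc$ for some $a\in\bar G$, and this holds for all $a$ if $|\bar G|$ is bounded. A point with such a label is a guide unless it is in $X$, or is in a triple with two points of $X$, or gives an unpopular coset. There are $O(k|\bar G|v^{0.995})$ such exceptions.
\end{proof}

We now choose $w$. Let $\sigma(s)=\sigma_w(s)$ be the proportion of $a\in G_w$ with $\|12a\|\le s$. Note that $\|ja\|=|j|\,\|a\|$ whenever the right side is at most $1/2$. If $G$ has a nonzero element of norm at most $s$, and $s\le s'\le1/10$, then translating by its multiples shows that
\begin{equation}\label{e:pack}
\sigma(s')\gg(s'/s)\,\sigma(s)\qquad\text{and}\qquad\mu(B(s'))\gg(s'/s)\,\mu(B(s)).
\end{equation}
Call a nonzero $u\in G$ an \emph{axis} if each $a\in B(w^{-1/2})$ equals $ju$ for an integer $j$ with $\|a\|=|j|\,\|u\|$. Given an axis and $x\in S\setminus X$, consider these integers for the defects of the triples that meet $S$ only in $x$. The \emph{spread} $s_x$ is the length of a shortest interval that contains all but at most $v^{0.995}$ of them.

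\begin{lemma}\label{l:scale}
We can choose $w$ so that one of the following holds.
\begin{enumerate}[label={\rm(\Alph*)}]
\item $w=K^{40}w'$, where $w'\ge w_0$ and $\sigma_{w'}(K^{10}/w')\le K^{-100}/w'$.
\item $G$ has an axis $u$ with $\|u\|\le w^{-6}$, and $\sum_{x\in X^+\setminus X}s_x=o(|\langle u\rangle|)$, where $X^+=X_{w^{10}}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $\sigma_w(K^{10}/w)>K^{-100}/w$ for each $w=w_i$. If $B(K^{10}/w)=\{0\}$, then $|12G|\le w^2$. A guide for $\{0\}$ then lets us greedily choose a cover of $X$ that avoids $\Omega$ and has defect $\tau$, which is impossible. So a nonzero element $u=u_i$ of least norm has $\|u\|\le K^{10}/w$.

Lift $G\le(\R/\Z)^{\Gamma_w}$ to a lattice in $\R^{\Gamma_w}$. If $u$ is not an axis, then some sublattice of rank $2$ has successive minima at most $K^{10}/w$ and $w^{-1/2}$. Translating along a reduced basis gives $\sigma(K^{10}/w)=O(K^{10}w^{-3/2})$, a contradiction. So $u$ is an axis. If $\bar G$ is a quotient of $G/\langle u\rangle$, then translating by multiples of $u$ within $\{a:12a\in\langle u\rangle\}$ gives $\sigma(K^{10}/w)=O(K^{10}/(w|12\bar G|))$. Hence
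\begin{equation}\label{e:cross}
|12\bar G|=O(K^{110}).
\end{equation}
But $|12G_{w_i}|\gg K^{290}$. So, for $j>i$, the projection $G_{w_j}\to G_{w_i}$ sends $u_j$ to a nonzero multiple of $u_i$. It does not increase norms, so $\|u_i\|\le w_i^{-6}$ for $i<\omega$.

Let $Q_i$ be the order of $u_i$, and let $s^i_x$ denote spread for $w_i$. If $u_i$ projects to $au_0$ with $|a|$ least, then $Q_0\le|a|Q_i$ and $s^0_x=|a|s^i_x$. Hence $s^i_x/Q_i\le s^0_x/Q_0$. If the spreads $s_x^0$ for $x\in X_{w_\omega}\setminus X_{w_0}$ total at most $2Q_0$, then (B) holds for some $w_i$ by averaging.

Otherwise take $w=w_0$, and remove one class from $X_{w_\omega}$ to get an admissible $X'$ with total spread at least $Q_0$. For each $x\in X'\setminus X$, choose two triples through $x$ whose integers differ by at least $s_x$. By \eqref{e:cross}, $\langle u\rangle$ has a guide. For each $t\in X$, choose a triple with defect in the coset that the guide specifies. We can make these choices greedily so that they give covers of $X'$ that avoid $\Omega$, all with defect in $\tau+\langle u\rangle$. Changing from the lower to the higher triple, one $x$ at a time, moves the defect all the way round this coset in steps of norm at most $2r$. This contradicts Lemma~\ref{l:reduce}(c).
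\end{proof}

Fix such a $w$. Our error term will be $\lambda=K^{-10}$ in case (A), and $\lambda=K^{-10}+\sum_{x\in X^+\setminus X}s_x/|2G|$ in case (B). In both cases $\lambda=o(1)$. Let $r_0$ be the least norm of a nonzero element of $G$. Put $\delta=w^{-2}$ if $r_0\le w^{-6}$, and $\delta=w^{-6}$ otherwise, and let $B=B(\delta)$. By \eqref{e:pack}, and by projecting to $G_{w'}$ in case (A), we have
\begin{equation}\label{e:vol}
k\,\sigma(O(\delta))=O(K^{-50}),\qquad\text{and in case (A)}\quad\sigma(s)=O(K^{-100}s)\ \text{ for }r_0\le s=O(r).
\end{equation}

We need a smooth function supported on $B$. Fix an even function $\phi:\R\to[0,1]$, supported on $[-1,1]$, with $\phi(0)=1$ and $0\le\hat\phi(y)=O(e^{-\sqrt{|y|}})$. A convolution square of the usual bump function will do. Let $\chi_1,\dots,\chi_n$ be a maximal dissociated subset of $\Gamma_w$, so that $n\le K$, and let $h(a)=\prod_i\phi(\|\chi_i(a)\|/\delta_i)$. In case (A), take all $\delta_i=\delta/K$. In case (B), arrange that $\|\chi_1(u)\|=\|u\|$, and take $\delta_1=\delta$ and $\delta_i=K\delta$ for $i>1$. In both cases $h$ is supported on $B$.

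By Poisson summation, $h(a)=\mathbb E\,e(\boldsymbol\chi(a))$ for a random character $\boldsymbol\chi=\sum m_i\chi_i$. Here the $m_i$ are independent and symmetric, with variances $O(\delta_i^{-2})$. It follows that
\begin{equation}\label{e:second}
h(a+b)+h(a-b)-2h(a)=O(\kappa\|b\|^2/\delta^2),
\end{equation}
where $\kappa=K^3$ in case (A) and $\kappa=1$ in case (B). Outside an event of probability $O(v^{-3})$, which is negligible below, all $|m_i|\le K/\delta_i$. Then $\|\boldsymbol\chi(a)\|\le K^3\|a\|/\delta$ for all $a$, and Lemma~\ref{l:F} gives $F(\boldsymbol\chi)=O(v^{0.22})$ if $\boldsymbol\chi\ne0$.

Let $\bar h$ be the mean of $h$. It equals $\Pr(\boldsymbol\chi=0)$, and no character has a greater probability. Since $v\le\sum_{x,y}h(g(x)-g(y))=\bar hv^2+O(v^{0.44})$, we have $\bar h\ge1/(2v)$. So, by Parseval's identity, the function $a\mapsto\sum_xh(a-g(x))/(v\bar h)$ is within $v^{-1/4}$ of $1$ in $L^2(\mu)$. Integrating it over $Y+B$ shows that, for every $Y\subseteq G$,
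\begin{equation}\label{e:equi}
|\{x:g(x)\in Y\}|\le(\mu(Y+B)+v^{-1/4})v.
\end{equation}
The same argument with all $\delta_i=w^{-6}/K$ gives $\mu(B(w^{-6}))\ge1/(2v)$. By \eqref{e:vol} and \eqref{e:equi}, for any $a\in G$ and $j\in\{1,2,3,4\}$,
\begin{equation}\label{e:ball}
|\{x:jg(x)\in a+B(O(\delta))\}|=O(\lambda v/k).
\end{equation}

For $t\in X$, call $x$ a \emph{$t$-tail}, with \emph{head} $y=t\circ x$, if $x,y\notin X$ and $2g(x)+g(y)-c\in B$. The triple $\{t,x,y\}$ then has defect in $g(t)-g(x)+B$. The next lemma is the source of all the defects that we use.

\begin{lemma}\label{l:tails}
Let $C$ be a coset of a subgroup $H\supseteq B(r)$ of bounded index. There are at least $(\mu(C)-O(\lambda))v$ pairs $(t,x)$ such that $x$ is a $t$-tail and $g(x)\in C$.
\end{lemma}

\begin{proof}
In case (B), for this proof only, shift the label of each $x\in X^+\setminus X$ by a multiple of $u$ so that the interval defining $s_x$ contains $0$. This affects $v^{o(1)}$ tails and changes each $F(\chi)$ by $v^{o(1)}$. It does not change $F(\chi)$ if $\chi(u)=0$. Let
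\[
\Sigma=\sum\big(h(2g(x)+g(y)-c)-h(g(x)-g(y))\big),
\]
summed over ordered pairs of distinct points $x,y\notin X$ with $g(x)\in C$.

We first show that $\Sigma=(\mu(C)+O(\lambda))v$. By \eqref{e:equi} and \eqref{e:ball}, the omitted terms with $x=y$ total $-(\mu(C)+O(\lambda))v$. So we must show that the sum with these terms included is $O(\lambda v)$. Expand it in terms of $\boldsymbol\chi$, and expand $1_C$ in characters of $G/H$. The contribution of $\boldsymbol\chi=0$ vanishes. If $2\boldsymbol\chi$ is nonzero on $H$, then the contribution is $O(v^{0.44})$ by Lemma~\ref{l:F}.

The remaining nonzero characters have total probability $O(\sigma(6\delta))$, as is seen by averaging $h(2a)$ over $H$. Each contributes $O(v(k+\Delta(\boldsymbol\chi)))$. They have bounded order, so they vanish on $B(\delta/K^4)$. In case (B), or if $r_0>r$, they therefore vanish on $B(r)$, and $\Delta(\boldsymbol\chi)=O(k)$. Otherwise put $s=\max(r_0,\delta/K^4)$. Then $\Delta(\boldsymbol\chi)=O(k+K^{11}/s)$ and $\sigma(6\delta)=O(K^{-96}s)$. In all cases \eqref{e:vol} gives the required bound.

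Now group the terms of $\Sigma$ by triples. The triples that meet $X$ contribute at most the number of pairs $(t,x)$ in the statement. It remains to show that the others contribute $O(\lambda v)$. Such a triple, with defect $b$, contributes $h(a+b)+h(a-b)-2h(a)$ for each unordered pair of its points that have labels in $C$, where $a$ is the difference of the labels. This vanishes unless $\|a\|\le\delta+\|b\|$.

Fix $x\notin X$ and $s=O(r)$. If a triple $\{x,y,z\}$ with $\|b\|\le s$ contributes, then one of $g(y)-g(x)$, $g(z)-g(x)$ and $2g(y)+g(x)-c$ has norm $O(s+\delta)$. By \eqref{e:second} and \eqref{e:equi}, these triples contribute in total
\begin{equation}\label{e:point}
O\big(\min(1,\kappa s^2/\delta^2)\,(\sigma(O(s+\delta))+v^{-1/4})\,v\big).
\end{equation}
In case (A), the triples that avoid $S$ contribute $O(v^{1/2})$ by \eqref{e:second}. Assign every other triple to a point $x$ of greatest weight, and take $s=\nu_x$. Only points with $\nu_x\ge r_0$ matter. So, by \eqref{e:vol}, the bound \eqref{e:point} is $O(K^{-97}\nu_xv)$, and these bounds sum to $O(\lambda v)$.

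In case (B), the triples that avoid $X^+$ contribute $O(v/w)$, by \eqref{e:second} and Lemma~\ref{l:reduce}(b) for $w^{10}$. For $x\in X^+\setminus X$, take $s=s_x\|u\|$. This accounts for all but $2v^{0.995}$ of the triples through $x$. Since $u$ is an axis, we may replace $\sigma(O(s+\delta))$ in \eqref{e:point} by $(s+\delta)/(\|u\|\,|2G|)$. So $x$ contributes $O(s_xv/|2G|+v^{0.995})$, and again the sum is $O(\lambda v)$.
\end{proof}

To form a sumset from these defects, we must allow for triples that intersect. We use the theorem of Kelley and Meka \cite[Theorem 1.2]{KelMek} that a subset of $\{1,\dots,n\}$ with density at least $2^{-j}$, where $j\ge1$, has at least $2^{-O(j^{12})}n^2$ solutions to $x+y=2z$.

Let $\Omega$ and $\tau$ correspond to $X'=X$, and let $D_0$ be the sum of $\lfloor1/(10r)\rfloor$ copies of $B(r)$. For each $t\in X$, choose at random $\lceil v^{0.1}\rceil$ \emph{samples} from the triples through $t$ whose other points avoid $X\cup\Omega$. With probability $1-o(1)$, samples at different points are disjoint. There are $2^{O(K^2)}$ sets that are cosets, or preimages of arcs under characters. So, with probability $1-o(1)$, each such set that is popular for $t$ contains the defect of a sample at $t$. Fix samples with these properties.

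\begin{lemma}\label{l:sumset}
We can discard $O(\lambda v)$ tails, including each $t$-tail whose head is a $t$-tail, so that the following holds. Let $y_tv$ be the number of remaining $t$-tails. Let $W_t$ be the set of elements within $2\delta$ of the defect of one of their triples, or of a sample at $t$. For $I\subseteq X$, put $y_I=\sum_{t\in I}y_t$ and $W_I=\sum_{t\in I}W_t$. Then $\tau\notin W_X+D_0$, the stabiliser of $W_X+D_0$ has measure $o(1)$, and
\begin{equation}\label{e:tight}
y_X=1+O(\lambda),\qquad y_I-O(\lambda)\le\mu(W_I)\le\mu(W_I+D_0)\le y_I+O(\lambda)\quad\text{for all }I.
\end{equation}
\end{lemma}

\begin{proof}
Discard a tail if it or its head lies in $\Omega$ or in a sample. Also discard each $t$-tail $x$ whose head is a $t$-tail. For these, $3g(x)-c\in B(3\delta)$, so \eqref{e:ball} bounds their number. We make one more round of deletions, so that any choice of one triple for each $t$ can be made into a matching with almost the same total defect. By Lemma~\ref{l:reduce}(c), this gives $\tau\notin W_X+D_0$.

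Suppose first that $\mu(B)\ge w^3/v$. Discard a $t$-tail if fewer than $10k$ of the $t$-tails present before this round have defects within $2\delta$ of its own. A set of elements more than $2\delta$ apart has size at most $1/\mu(B)$. So we lose at most $10k^2/\mu(B)=O(\lambda v)$ tails. We can now greedily replace the chosen triples of tails by disjoint ones, changing the total defect by an element of norm $O(k\delta)=o(1)$.

Otherwise \eqref{e:pack} shows that $r_0>w^{-6}$. So $B=\{0\}$ and $|G|>v/w^3$. By Lemma~\ref{l:guide}(a), the Sylow $2$-subgroup of $G$ has order at most $2\Lambda$, and $G$ has a cyclic subgroup of odd order and index at most $\Lambda^2$. Let $Z_t$ be the set of labels of the $t$-tails present before this round. If triples of tails with labels $z$ and $z'$ meet outside $X$, then one label is the image of the other under a map $L$ of the form $z\mapsto c-2z$, or $z\mapsto z+i$ with $2i=0$.

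For each $L$ and all distinct $t,t'$, discard the $t$-tails with label $z$ if $L(z)\in Z_{t'}$ and $z+L(z)$ has fewer than $\Lambda^2$ representations in $Z_t+Z_{t'}$. Consider the labels discarded for one choice of $L,t,t'$, within one coset of the cyclic subgroup. Each three-term progression among them gives a representation of $z+L(z)$. Here $z$ is its first term for the first kind of map, and its middle term for the second. So there are at most $\Lambda^2$ progressions per label. By the Kelley--Meka theorem, these labels have density at most $\exp(-(\log v)^{1/13})$. Hence, by \eqref{e:equi}, we lose $O(\lambda v)$ tails in all. Whenever two chosen triples meet, replace them using another representation of the same sum. Only $O(\Lambda+k)$ representations give triples that meet each other or another current triple. So this process ends in a matching.

Let $H$ be the stabiliser of $W_X+D_0$. We claim that $\mu(H)=o(1)$ and
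\begin{equation}\label{e:loss}
\sum_{t\in X}\min(\mu(W_t),\mu(H))=O(\lambda).
\end{equation}
If $B(r)\subseteq H$, then $\mu(H)<w^{-2}$, since otherwise a guide and the samples would put $\tau$ in $W_X+H$. This gives the claim. If $B(r)\not\subseteq H$, then Kneser's theorem, applied with the copies of $B(r)$ as separate summands, gives $\mu(H)=O(r)$. In case (B) we can use copies of $\{0,\pm u\}$ instead. This gives $\mu(H)=O(w^{-6})$, which suffices. In case (A), at most $2K^{11}w'$ points lie in $X_{w'}$ or have weight above $1/w'$ for $w'$. They contribute $O(K^{-20})$ to \eqref{e:loss}. For any other $t$, the set $W_t$ projects into the ball of radius $2/w'$ in $G_{w'}$. So these $t$ contribute at most $kK^{-100}/w'=K^{-57}$. This proves the claim.

By \eqref{e:equi}, $\mu(W_t)\ge y_t-v^{-1/4}$. The stabiliser of $W_I$ lies in $H$, so Kneser's theorem and \eqref{e:loss} give $\mu(W_I)\ge y_I-O(\lambda)$. With Lemma~\ref{l:tails}, this gives $y_X=1+O(\lambda)$. The upper bound follows because $W_I+D_0$ is disjoint from $\tau-W_{X\setminus I}$.
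\end{proof}

\section{Proof of Theorems \ref{t:main} and \ref{t:orders}}\label{s:main}

We continue with the same sequence of systems, and ``tail'' now means a tail that remains after Lemma~\ref{l:sumset}. In particular, each $y_t\le1/2$. We may assume that the $i$th largest $y_t$ converges for each fixed $i$. When the limit is positive, we call the point \emph{heavy}. We call its set $W_t$ a \emph{part}, and the limit is the \emph{mass} of that part.

Let these masses total $1-\gamma$. If $\gamma>0$, remove a slowly growing number of the points with largest $y_t$. This leaves a set of \emph{thin} points, with $\max y_t=o(1)$ and $\sum y_t=\gamma+o(1)$. Split them into three \emph{bundles} $I$ with $y_I\to\gamma/3$, and regard each $W_I$ as a part of mass $\gamma/3$. The masses of all the parts total $1$. So either there are at least three parts, or there are exactly two, coming from heavy points of mass $1/2$.

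\begin{lemma}\label{l:full}
For each part $Y$, of mass $y$, there is an $\varepsilon>0$ with the following property. Along no subsequence is there a subgroup $H$ of bounded index such that the cosets in which $Y$ has density at least $1-\varepsilon$ have total measure at least $y/3$.
\end{lemma}

\begin{proof}
Suppose that there is such an $H$, with $\varepsilon$ small. We may assume that $G/H$ is fixed and that the densities of $Y$ in the cosets converge. By \eqref{e:tight}, the limiting density function is invariant under $D_0$. It is also invariant under $W_t-W_t$ for every thin $t$ not used in $Y$. Replace $H$ by the stabiliser of this function. Then $B(r)\subseteq H$, and each of these sets $W_t$ lies in one coset.

If $Y$ comes from a bundle, then the sum of the other two bundles lies in one coset. So $\mu(H)\ge2\gamma/3$. This contradicts $\gamma/3\ge(1-\varepsilon)\mu(H)$.

So $Y=W_t$ with $t$ heavy. By \eqref{e:equi}, for any $t'\in X$, a coset $C$ contains the labels of at most $(\mu(W_{t'}\cap(g(t')-C))+o(1))v$ of the $t'$-tails. By \eqref{e:tight}, this is an asymptotic equality. Call $C$ \emph{rich} if $Y$ has limiting density at least $1-\varepsilon$ in $g(t)-C$. Almost all points are guides for $H$, and the coset that a guide specifies for $t'$ always meets $W_{t'}$. Two subsets of cosets whose densities total more than $1$ have a whole coset as their sum. We use this to show that $\tau\in W_X$, contrary to Lemma~\ref{l:sumset}.

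If $\gamma>0$, take $\varepsilon<\gamma$, and use a guide that is a $t$-tail with label in a rich coset. The sum of the thin sets has density at least $\gamma-o(1)$ in its coset, so we are done.

If $\gamma=0$, choose $n$ heavy points with total mass at least $1-y/10$, and take $\varepsilon<1/(4n)$. For a rich coset $C$, let $C'$ be the coset $c-2C+H$. At least a proportion $1-\varepsilon-o(1)$ of the points with labels in $C'$ are heads of $t$-tails with labels in $C$. So the cosets $C'$ are distinct, and their total measure is at least $y/3$. By Lemma~\ref{l:tails}, some $C'$ contains the labels of at least $\mu(H)v/(2n)$ of the $t'$-tails, where $t'$ is one of the $n$ points. Hence some guide is both such a head and such a $t'$-tail. This forces $t'\ne t$. In the cosets specified by this guide, $W_t$ and $W_{t'}$ have densities at least $1-\varepsilon-o(1)$ and $1/(2n)-o(1)$, and again we are done.
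\end{proof}

We need the following consequence of an inverse theorem of Griesmer \cite[Theorem 1.15]{Gri}. For each $\varepsilon>0$ there are $\varepsilon'>0$ and $n$ as follows. Suppose that $Y,Y'$ are subsets of a finite abelian group with $\mu(Y),\mu(Y')>\varepsilon$ and $\mu(Y+Y')\le\mu(Y)+\mu(Y')+\varepsilon'$. Then some subgroup $H$ of index at most $n$ satisfies one of these conditions.
\begin{enumerate}[label=(\Roman*)]
\item $\mu(Y+Y'+H)\le\mu(Y+Y')+\varepsilon\mu(H)$.
\item One of $Y,Y'$ meets at least two cosets of $H$, and has density at least $1-\varepsilon$ in all but at most one of the cosets that it meets.
\item For some character $\chi$ of $H$ and arcs $J,J'$, the sets $Y,Y'$ lie in translates of $\chi^{-1}(J),\chi^{-1}(J')$, and miss less than $\varepsilon$ of the measure of these translates.
\end{enumerate}

\begin{lemma}\label{l:three}
There are exactly two parts.
\end{lemma}

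\begin{proof}
Suppose that there are at least three. Let $Y$ be a part of greatest mass $y$, and let $Y'$ be another part, of mass $y'$. Then $y+y'<1$. By \eqref{e:tight}, we can apply Griesmer's theorem with any small fixed $\varepsilon$. Lemma~\ref{l:full} excludes (II).

In case (I), enlarge $H$ to the stabiliser of $Y+Y'+H$. By Kneser's theorem, $(Y+H)\setminus Y$ and $(Y'+H)\setminus Y'$ have total measure at most $(1+2\varepsilon)\mu(H)$. The stabiliser of $Y+Y'$ has measure $o(1)$, so $Y+Y'\neq Y+Y'+H$. Thus there are two cosets, met by $Y$ and $Y'$ respectively, in which their densities total at most $1$. Their densities in any other cosets that they meet are then at least $1-2\varepsilon$. By Lemma~\ref{l:full}, there are no such other cosets.

Now let $\varepsilon\to0$ slowly. We find that $Y$ and $Y'$ each lie in one coset of a subgroup $H$. Moreover, either $\mu(H)\le y+y'+o(1)$, or $Y$ is all but $o(1)$ of a translate of $\chi^{-1}(J)$. In the second case, Lemma~\ref{l:full} shows that the order of $\chi$ tends to infinity, so $Y-Y$ generates $H$. This also holds in the first case, since otherwise $Y$ would almost fill a coset of a subgroup of index $2$ in $H$. Thus $H$ does not depend on $Y'$, and every part lies in a coset of $H$. By \eqref{e:tight}, $H=G$. So the second case holds.

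Suppose that $W\neq\emptyset$ and $\mu(Y+W)\le y+\mu(W)+o(1)$, where the right side is bounded away from $1$ from below. We claim that $\chi(W)$ lies in an arc of length $\mu(W)+o(1)$. Approximating $\chi(W)$ by a subset of bounded size shows that $\mu(Y+W)\ge\sum\min(\ell,y)-o(1)$, where $\ell$ runs over the lengths of the gaps in $\chi(W)$. So some gap is longer than $y$, and the other terms total at most $\mu(W)+o(1)$. If $\chi$ has order $Q$, then there are at least $\mu(W)Q$ gaps, each of length at least $1/Q$. So no second gap has length $y$ or more, and the claim follows.

By \eqref{e:tight}, the claim applies to $Y'$, which can therefore take the role of $Y$. It follows that a shortest arc containing $\chi(W_t)$ has length $\ell_t\le y_t+o(1)$, uniformly in $t$. For $\varepsilon<1/20$, the points with $y_t\le\varepsilon$ can be split into $O(1)$ sets $I$, each with $y_I\le1/10$ and each avoiding the points used in $Y$ or those used in $Y'$. Each $\chi(W_I)$ lies in an arc of length less than $1/4$, so the lengths $\ell_t$ for $t\in I$ total less than $1/4$. Hence these points have $\sum\ell_t^2=O(\varepsilon)+o(1)$. Also, $\chi(D_0)$ lies in an arc of length $o(1)$. For nonzero $a\in B(r)$, the set $D_0$ contains $ja$ for $0\le j\le1/(40\|a\|)$. So $\|\chi(a)\|\le\|a\|$ on $B(r)$.

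Let $\theta(x)=\chi(g(x))$, except that for $t\in X$ we subtract the centre of the arc for $t$. For a triple $T$, let $s(T)=\|\sum_{x\in T}\theta(x)-\chi(c)\|$. We estimate $\sum_Ts(T)^2$ in two ways.

The triples that avoid $X$ contribute at most $v\sum\nu_x^2=o(v)$. By the choice of the samples, all but $2v^{0.995}$ of the triples through $t\in X$ have $s(T)\le\ell_t/2$. Let $t$ be heavy, of mass $z$. By \eqref{e:equi}, the triples of its $(z+o(1))v$ tails are asymptotically uniformly distributed over its arc. So $t$ contributes at most
\[
\Big(\frac{z^3}{12}+\Big(\frac12-z\Big)\frac{z^2}4+o(1)\Big)v=\Big(\frac{z^2}8\Big(1-\frac{4z}3\Big)+o(1)\Big)v\le\Big(\frac{3z}{128}+o(1)\Big)v.
\]
Altogether, $\sum_Ts(T)^2\le(3/128+o(1))v$.

For a lower bound, fix $n$ and let
\[
\psi(a)=\sum_{j=1}^n\Big(1-\frac jn\Big)\frac{\cos2\pi ja}{2\pi^2j^2}.
\]
The function $1-\psi''$ is the Fej\'er kernel, so $\psi''\le1$. By Lemma~\ref{l:F}, $\sum_xe(j\theta(x))=O(v^{0.22})$ for each fixed $j\ne0$. Hence
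\[
\sum_{x\ne y}\big(\psi(2\theta(x)+\theta(y)-\chi(c))-\psi(\theta(x)-\theta(y))\big)=(\psi(0)+o(1))v.
\]
A triple $T$ contributes to the left side three expressions of the form $\psi(a+s(T))+\psi(a-s(T))-2\psi(a)$. Each is at most $s(T)^2$. Since $\psi(0)\to1/12$ as $n\to\infty$, we obtain $\sum_Ts(T)^2\ge(1/36-o(1))v$. This is a contradiction, because $1/36>3/128$.
\end{proof}

Let $t_1$ and $t_2$ be the two heavy points. We show that they account for every defect in some quotient of $G$.

\begin{lemma}\label{l:two}
There are an odd prime $\ell$, a surjective homomorphism $\pi:G\to\Z_\ell$ that vanishes on $B$, and a map $\bar g:V\setminus\{t_1,t_2\}\to\Z_\ell$ that agrees with $\pi g$ outside $X$, such that $\bar g$ has sum $\pi(c)$ on every triple that avoids $t_1$ and $t_2$.
\end{lemma}

\begin{proof}
Put $I=X\setminus\{t_1,t_2\}$ and $\xi=1-y_{t_1}-y_{t_2}+\lambda=o(1)$. Let $Z=g(t_1)-W_{t_1}$ and $f=2\cdot1_Z-1$, and let $\rho(a)=\mu((Z+a)\mathbin{\triangle}Z)$. The set $Z$ contains $g(x)+B$ for each $t_1$-tail $x$. By \eqref{e:tight}, $\rho=O(\xi)$ on $D_0$ and on $W_I-W_I$.

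The set $B$ spans $G/2G$. Otherwise the labels of all heads would lie in one coset of a subgroup of index $2$ that contains $B$. By \eqref{e:equi}, $Z$ would then almost fill the other coset, contrary to Lemma~\ref{l:full}. So the sum $b$ of a random subset of at most $K$ suitable elements of $B$ is uniform modulo $2G$. If $a\in G$ is uniform and independent of $b$, then $a'=c-2a+b$ is uniform.

By \eqref{e:equi} and \eqref{e:tight}, at most $(1/2+O(\xi))v$ points have labels within $2K\delta$ of $Z$, and these include the $t_1$-tails. So, for all but $O(\xi v)$ of the $t_1$-tails $x$, the label of the head is further than $2K\delta$ from $Z$. For such $x$ and $a\in g(x)+B$, we have $a\in Z$ and $a'\notin Z$. These elements $a$ have measure at least $1/2-O(\xi)$. Hence $f(a')=-f(a)$ with probability $1-O(\xi)$. It follows that, for all elements $a$ and characters $\chi$,
\begin{equation}\label{e:double}
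\rho(2a)\le\rho(a)+O(\xi)\qquad\text{and}\qquad|\hat f(\chi)|\le|\hat f(-2\chi)|+O(\xi).
\end{equation}

Next let $X'$ be admissible, with corresponding $\Omega'$ and $\tau'$. We claim that
\begin{equation}\label{e:compare}
\rho(d(M)-d(M'))=O(\xi)
\end{equation}
for any covers $M,M'$ of $X'\setminus\{t_1,t_2\}$ that avoid $\Omega'\cup\{t_1,t_2\}$. Set aside the $t_1$-tails and $t_2$-tails whose triples meet $\Omega'$ or $M$. Also set aside a $t_1$-tail $x$ if its triple $T_1$ meets the triple $T_2$ of a $t_2$-tail with $d(T_1)+d(T_2)+d(M)-\tau'\in B(4\delta)$. For such $x$, either $g(x)$ or $4g(x)$ lies in one of three fixed balls of radius $O(\delta)$. So, by \eqref{e:ball}, we have set aside $O(\lambda v)$ tails. The others define subsets $W'_i\subseteq W_{t_i}$ of measure at least $1/2-O(\xi)$, and $\tau'\notin W'_1+W'_2+d(M)$ by Lemma~\ref{l:reduce}(c). Thus $W_{t_1}+d(M)$ differs from the complement of $\tau'-W_{t_2}$ in measure $O(\xi)$. The same holds for $M'$, which proves \eqref{e:compare}.

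Let $D=\{a:\rho(a)\le C_1\xi\}$, where $C_1$ is a sufficiently large constant. Then $D$ contains $D_0$, $W_I-W_I$ and all the differences in \eqref{e:compare}. In case (B), remove from $X^+$ the class with least total spread, and choose two triples at each remaining point outside $X$ as in the proof of Lemma~\ref{l:scale}. By \eqref{e:compare}, and using $B(r)$ to fill the gaps, $D$ contains at least $\frac34\sum_{x\in X^+\setminus X}s_x$ multiples of $u$. In this case $|2G|\ge|G|/2$, because $B\subseteq\langle u\rangle$ spans $G/2G$. Together with $\mu(D)\ge\mu(W_I)\ge y_I-O(\lambda)$, this shows that in both cases
\begin{equation}\label{e:xi}
\xi=O(\mu(D)+K^{-10}).
\end{equation}

Suppose that $D$ generates $G$. Since $|G|\le2^K$, each element is a sum of at most $K^2$ terms $2^ia$ with $a\in D$ and $i\le K$. By \eqref{e:double} and subadditivity, $\rho=O(K^3\xi)$ everywhere. The mean of $\rho$ is $1/2+o(1)$, so $\xi\gg K^{-3}$. Hence $\mu(D)\gg\xi$ by \eqref{e:xi}. Let $D'$ be the sum of $j=\lfloor1/(10C_1\xi)\rfloor$ copies of $D$. Then $\rho\le1/10$ on $D'$, so $D'\ne G$, and Kneser's theorem gives $\mu(D')\ge j\mu(D)/2\gg1$.

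The autocorrelation of $f$ is at least $4/5$ on $D'$. So $\sum_\chi|\hat f(\chi)|^4\gg1$, and $|\hat f(\chi)|\gg1$ for some $\chi$. This $\chi$ is nonzero, since $f$ has mean $o(1)$. By \eqref{e:double} and Parseval's identity, the sequence $(-2)^i\chi$ repeats after boundedly many steps, so $\chi$ has bounded order. For $a\in D$, we have $|\hat f(\chi)|\,|e(\chi(a))-1|\le2\rho(a)=o(1)$. Therefore $\chi$ vanishes on $D$, a contradiction.

So some surjection $\pi:G\to\Z_\ell$, with $\ell$ prime, vanishes on $D$. As $B\subseteq D$, the prime $\ell$ is odd. For $t\in I$, the map $\pi$ is constant on $W_t$. By the choice of the samples, we can define $\bar g(t)$ so that all but $2v^{0.995}$ of the triples through $t$ have sum $\pi(c)$. All triples that avoid $X$ also have this sum. Finally, let $T$ be any triple that avoids $t_1$ and $t_2$. The set $X'=X\cup T$ is admissible, since there are four classes. Choose $M$ and $M'$ in \eqref{e:compare} so that $T\in M$, and so that all the triples of $M\setminus\{T\}$ and of $M'$ have sum $\pi(c)$. They cover the same points of $X$, and $\pi(d(M)-d(M'))=0$. So $T$ has sum $\pi(c)$ as well.
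\end{proof}

It remains to use the primality of $v-2$.

\begin{proof}[\textbf{\textup{Proof of Theorem \ref{t:orders}}}]
We derive a contradiction from Lemma~\ref{l:two}. Write $c$ for $\pi(c)$, and let $n_a$ be the number of points with $\bar g(x)=a$. Call a point \emph{typical} if, for each $i\in\{1,2\}$, it is a $t_i$-tail or the head of one. Almost all points are typical. So, by \eqref{e:equi}, a proportion $1-o(1)$ of the elements of $\Z_\ell$ are labels of typical points. If $\ell$ is bounded, then all of them are.

Let $x$ be typical, with label $z$. Each $t_i\circ x$ has label $c-2z$ or $(c-z)/2$. So if $a,b,z$ are distinct and have sum $c$, then $y\mapsto x\circ y$ is a bijection between the points labelled $a$ and those labelled $b$. Hence $n_a=n_b$. If $\ell\to\infty$, this relates each $a$ to almost all $b$. If $\ell$ is bounded and $3a=c$, it relates $a$ to every other $b$. Thus all the $n_a$ are equal, except possibly when $\ell=3$ and $c\neq0$.

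In that case the same map gives $n_z-1=n_{z+c}-m(x)$, where $m(x)$ is the number of $i$ for which $x$ is a $t_i$-tail. So $m(x)$ depends only on $z$. The numbers of $t_i$-tails with labels $z$ and $z-c$ total $(1/3+o(1))v$ for every $z$. Hence each of these numbers is $(1/6+o(1))v$. Therefore $m(x)=1$, and again all the $n_a$ are equal.

It follows that $\ell$ divides the prime $v-2$. So $\ell=v-2$ and $\bar g$ is a bijection. Translate the labels so that $c=0$, and identify points with their labels. For $x\ne0$, the triples through the pairs $\{x,-2x\}$ and $\{x,-x/2\}$ must contain $t_1$ or $t_2$. These account for all the triples that join $x$ to $t_1$ or $t_2$. Hence $\{0,t_1,t_2\}$ is a triple, and any three distinct nonzero elements with sum $0$ form a triple. Since $\ell\equiv1\pmod3$, there is an element $\zeta\in\Z_\ell$ of multiplicative order $3$. The triple $\{0,t_1,t_2\}$ and the triples $\{x,\zeta x,\zeta^2x\}$ for $x\ne0$ form a parallel class. This is the required contradiction.
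\end{proof}

\begin{proof}[\textbf{\textup{Proof of Theorem \ref{t:main}}}]
Let $q$ be $C_0!$ times the least power of $3$ that exceeds $(\log x)^{C_0}$. By the Siegel--Walfisz theorem, the number of $v\in(x/2,x]$ for which $v-2$ is a prime congruent to $1$ modulo $q$ is $\gg x/(\log x)^{C_0+1}$. The number of $v\in(x/2,x]$ that violate condition (iii) of Theorem~\ref{t:orders} is $O(x(\log x)^{C_0}\exp(-(\log\log x)^2/3))$, which is of smaller order. The result now follows from Theorem~\ref{t:orders}.
\end{proof}

Our proof gives no value for $C_0$, so it does not identify any particular order at which the conjecture fails. Nor does it determine the orders for which a system with no parallel class exists. The examples in \cite{BryHor} show that some arithmetic restriction is needed in Theorem~\ref{t:orders}. However, they require every prime factor of $v-2$ to be of a special kind, and they have two exceptional points just as in Lemma~\ref{l:two}. This leads us to the following conjecture.

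\begin{conjecture}
The set of $v\equiv3\pmod6$ for which some Steiner triple system of order $v$ has no parallel class has density $0$.
\end{conjecture}

\end{document}
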